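\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
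\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\ }

\title{The minimal order of the iterated sum-of-divisors function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N37, 11A25, 11N36}
\keywords{minimal order, iterated function, sum of divisors, prime chain}

\begin{document}
\begin{abstract}
Let $\sigma_k$ be the $k$-fold iterate of the sum-of-divisors function. Schinzel conjectured in 1959 that
\[
 \liminf_{n\to\infty}\frac{\sigma_k(n)}{n}<\infty
\]
for every $k$. This was known only for $k\le3$, the last case being a theorem of Maier from 1984.

Here we prove the conjecture for all $k$. Moreover, for $k\ge2$ and every sufficiently large fixed $K$, we show that
\[
 \#\{n\le x:\sigma_k(n)\le Kn\}=\frac{x}{(\log x)^{k-1+o(1)}},
\]
and we obtain the same count for large values of the iterates of Euler's function. The lower bound extends to arbitrary compositions of these functions. It rests on a Hardy--Littlewood formula for prime chains, on average over small multipliers that are built from prescribed primes.
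\end{abstract}
\maketitle

\section{Introduction}
\subsection{Extremal orders of multiplicative functions}
The extremal orders of the classical multiplicative functions have been known for more than a century; see Wigert~\cite{Wi} for the divisor function and Gronwall~\cite{Gr} for the sum of divisors $\sigma$. The proofs optimise one prime at a time, which is no longer possible once a function is composed with itself. The logarithmic maximal order of the second iterate of the divisor function was found by Buttkewitz, Elsholtz, Ford and Schlage-Puchta~\cite{BEFS}. Elsholtz, Technau and Technau~\cite{ETT} extended this to a class of functions whose values at prime powers are governed by the exponent. They also list several problems on iterates that remained out of reach, and the present paper solves one of them.

Write $\sigma_k$ and $\varphi_k$ for the $k$-fold iterates of $\sigma$ and of Euler's function $\varphi$, and $\log_k$ for that of the logarithm. Schinzel~\cite{Sch} conjectured that
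\begin{equation}\label{eq:Schinzel}
 \liminf_{n\to\infty}\frac{\sigma_k(n)}{n}<\infty\qquad\text{for every }k.
\end{equation}
This is trivial for $k=1$. It is known for $k=2$ (see M\k{a}kowski and Schinzel~\cite{MS}), for $k=3$ (Maier~\cite{Mai}), and for all $k$ under Hypothesis~H (M\k{a}kowski~\cite{Mak}). The difficulty for larger $k$ can be described as follows.
\begin{enumerate}
\item The ratio $\sigma(m)/m$ is bounded precisely when the sum of the reciprocals of the primes dividing $m$ is bounded. This has to be arranged for each of $n,\sigma(n),\dots,\sigma_{k-1}(n)$.
\item A prime $q$ that divides $\sigma_j(n)$ exactly once puts $q+1$ into $\sigma_{j+1}(n)$. If there are many such $q$, then typically all small primes divide $\sigma_{j+1}(n)$. So one wants few prime factors in several successive generations.
\item A sieve produces primes $p$ for which $p+1$ has few prime factors. For $k\ge4$ one wants these factors to have the same property again. This confines all of them to a set of relative density zero, and the classical sieves do not give such control.
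\end{enumerate}

\subsection{On iterates of $\sigma$ and $\varphi$}
The quantitative form of the problem goes back to Erd\H{o}s~\cite{Er}. Put
\begin{align*}
 N_\sigma(k,K,x)&=\#\{n\le x:\sigma_k(n)\le Kn\},\\
 N_\varphi(k,K,x)&=\#\{n\le x:\varphi_k(n)\ge n/K\}.
\end{align*}
For fixed $K>2$, $t$ and $\varepsilon>0$, and large $x$, Erd\H{o}s proved that
\[
 \frac{x(\log_2x)^t}{\log x}<N_\varphi(2,K,x)<\frac{x}{(\log x)^{1-\varepsilon}},
 \qquad N_\varphi(3,K,x)<\frac{x}{(\log x)^{2-\varepsilon}},
\]
and he stated similar results for $\sigma$. Maier~\cite{Mai} obtained lower bounds with the matching exponent for $k=3$. We determine the exponent for every $k$. For the behaviour at typical integers, see~\cite{EGPS}.

We construct primes $p$ such that $p+1$ is a constant times one large prime and boundedly many very small ones. The large prime is again of this form. The small primes have the size of powers of $\log p$, and they are supplied by an induction on $k$. At their own scale they have logarithmic density, so restricting to them costs only a power of $\log_2p$.

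The analytic input is a mean square estimate of a kind that became available in 2026. It originates in the determinant method of OpenAI~\cite{OA}, which was developed further by L\"u, Wang and Wu~\cite{LWW}, Lichtman~\cite{Li} and Hughes~\cite{Hu}, and which has a forerunner in the work of Helfgott and Radziwi\l\l~\cite{HeR}. The closest earlier result is~\cite[Theorem~12 and (2.2)]{Hu}. It allows arbitrary coefficients on primes as small as a power of $\log x$, and it gives an averaged Hardy--Littlewood formula for pairs of primes. We claim no novelty for the existence of such estimates.

As these papers are very recent, we prove the version that we need from classical results. We take from them the reduction to a determinant equation, the division into major and minor arcs, the adjoining of auxiliary small primes, the removal of unbalanced lattices, and the encoding of divisibility by independent lines modulo primes. In our arrangement only one prime factor of each multiplier is treated as random. The matrix Chernoff inequality then replaces their analysis of long closed paths.

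\subsection{Plan of the paper}
The results for $\sigma$ and $\varphi$ are stated in Section~\ref{sec:proto}, and the general results behind them in Section~\ref{sec:general}. Section~\ref{sec:upper} deduces the former from the latter and proves the upper bound. After the preliminaries in Section~\ref{sec:aux}, the remaining sections prove the general results, beginning with the mean square estimate.

\section{The prototypes: $\sigma$ and $\varphi$}\label{sec:proto}
Our main result confirms~\eqref{eq:Schinzel}. As usual, $\Omega$ counts prime factors with multiplicity.

\begin{thm}\label{thm:Schinzel}
For every $k\ge1$ we have $\liminf_{n\to\infty}\sigma_k(n)/n<\infty$. More precisely, there is a constant $C_k$ such that infinitely many primes $p$ satisfy
\[
 \sigma_k(p)\le C_kp\qquad\text{and}\qquad\Omega(\sigma_j(p))\le C_k\quad(1\le j\le k).
\]
\end{thm}

The next theorem says how often such small values occur.

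\begin{thm}\label{thm:count}
Fix $k\ge2$ and let $f$ be $\sigma$ or $\varphi$.
\begin{enumerate}
\item For every $t\ge0$ there is a $K$ such that, for all large $x$,
\[
 N_f(k,K,x)\ge\frac{x(\log_2x)^t}{(\log x)^{k-1}}.
\]
\item For every fixed $K\ge1$ we have $N_f(k,K,x)\le x/(\log x)^{k-1+o(1)}$.
\end{enumerate}
In particular, $N_f(k,K,x)=x/(\log x)^{k-1+o(1)}$ for every sufficiently large fixed $K$.
\end{thm}

\section{Hypotheses and the general results}\label{sec:general}
Throughout, $p$ and $\ell$ denote primes, $x$ is large and $L=\log x$. We consider the following properties of a function $f:\NN\to\NN$.
\begin{itemize}
\item[(A.1)] $f$ is multiplicative, and there is an integer $h\ne0$ with $f(p)=p+h$ for all large $p$.
\item[(A.2)] $|\log(f(n)/n)|\ll\sum_{\ell\mid n}1/\ell$ for all $n$.
\end{itemize}
Both hold for $\sigma$, for $\varphi$ and for Dedekind's function $\psi$. Given $f_1,\dots,f_k$, put $F_j=f_j\circ\dots\circ f_1$.

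\begin{thm}\label{thm:primes}
Let $f_1,\dots,f_k$ satisfy \textup{(A.1)}. There is a constant $C$ such that, for large $x$, at least $xL^{-k-1}(\log L)^{-C}$ primes $p\le x$ satisfy
\[
 \Omega(F_j(p))\le C\quad\text{and}\quad p/C\le F_j(p)\le Cp\qquad(1\le j\le k).
\]
\end{thm}

\begin{thm}\label{thm:lower}
Let $k\ge2$, let $f_1,\dots,f_{k-1}$ satisfy \textup{(A.1)}, and let $f_k$ satisfy \textup{(A.2)}. For every $t\ge0$ there is a $K$ such that, for large $x$, at least $xL^{1-k}(\log L)^t$ integers $n\le x$ satisfy $n/K\le F_k(n)\le Kn$.
\end{thm}

Both theorems come from a count of prime chains, in the sense of~\cite{FKL}. Fix non-zero integers $h_1,\dots,h_k$, and let $W_i$ be the product of the primes $\ell\le k+1$ that do not divide $h_i$. For $\ba=(a_1,\dots,a_k)\in\NN^k$ define linear forms by
\begin{equation}\label{eq:forms}
 s_0(n)=n,\qquad s_i(n)=W_ia_is_{i-1}(n)+h_i\quad(1\le i\le k).
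\end{equation}
Let $\rho(\ell)$ be the number of roots of $s_0\cdots s_k$ modulo $\ell$, and put
\[
 \fS(\ba)=\prod_\ell\Bigl(1-\frac{\rho(\ell)}{\ell}\Bigr)\Bigl(1-\frac1\ell\Bigr)^{-k-1}.
\]
We call a set $\cN\subseteq(x,2x]$ of integers, depending on $x$, \emph{well distributed} if
\begin{itemize}
\item $|\cN|\ge x/L^2$, and no element of $\cN$ has a prime factor $\le e^{\sqrt L}$;
\item for every fixed $A$, each reduced class to a modulus $q\le L^A$ contains $|\cN|/\varphi(q)+O_A(xL^{-A})$ elements of $\cN$.
\end{itemize}
The primes in $(x,2x]$ are an example.

\begin{thm}\label{thm:chains}
For every $k\ge1$ there are pairwise disjoint, non-empty finite sets $\Theta_1,\dots,\Theta_k\subset(1/5,\infty)$ with the following property. Fix $h_1,\dots,h_k$ and $C$. For each $\theta\in\bigcup_i\Theta_i$, let $\cQ_\theta$ be any set of at least $L^\theta/(\log L)^C$ primes in $[L^\theta/C,L^\theta]$. Let $\cA_i$ be the set of products $\prod_{\theta\in\Theta_i}q_\theta$ with $q_\theta\in\cQ_\theta$, and let $\EE_\ba$ be the average over $\cA_1\times\dots\times\cA_k$. If $\cN$ is well distributed, then
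\[
 \EE_\ba\sum_{n\in\cN}\prod_{i=1}^k\Lambda(s_i(n))=(1+o(1))\,|\cN|\,\EE_\ba\fS(\ba),
 \qquad\text{and}\qquad\EE_\ba\fS(\ba)\gg_k1.
\]
\end{thm}

Nothing is assumed about the distribution of the sets $\cQ_\theta$ in residue classes. This is what makes an induction possible.

To state the mean square estimate, let $c_q$ be Ramanujan's sum and put
\[
 \Lambda_R(n)=\sum_{q\le R}\frac{\mu(q)}{\varphi(q)}c_q(n),\qquad
 E=\prod_{\ell\le L^{1/4},\ \ell\nmid h}\ell .
\]

\begin{thm}\label{thm:variance}
There is an absolute constant $B$ with the following property. Fix an integer $h\ne0$ and a constant $C$. Suppose that
\[
 L^B\le Z\le R\le L^C,\qquad Z^B\le P\le L^C,\qquad x\le S\le xL^C.
\]
Let $\cP$ be any set of primes in $(P,2P]$, and $\cD$ any set of divisors of $E$ in $(Z,2Z]$. Then
\[
 \sum_{s\le S}\Bigl|\sum_{p\in\cP}\sum_{d\in\cD}(\Lambda-\Lambda_R)(pds+h)\Bigr|^2\ll_{h,C}S(PZ)^2Z^{-1/4}.
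\]
\end{thm}

\section{Proof of Theorems~\ref{thm:Schinzel} and~\ref{thm:count}}\label{sec:upper}
Theorem~\ref{thm:Schinzel} follows from Theorem~\ref{thm:primes}, and Theorem~\ref{thm:count}\,(1) from Theorem~\ref{thm:lower}. It remains to prove the upper bound.

We use the following form of the upper bound sieve~\cite[Theorem~2.2]{HR}. Suppose that, for each $\ell\le z\le X$, we remove $\rho(\ell)\le k+1$ classes modulo $\ell$ from an interval of length $X$. Then the number of integers that remain is
\begin{equation}\label{eq:sieve}
 \ll_kX\prod_{\ell\le z}(1-\rho(\ell)/\ell).
\end{equation}

Let $h=1$ if $f=\sigma$ and $h=-1$ if $f=\varphi$. Put $n_0=n$, $n_{j+1}=f(n_j)$ and $T=(\log L)^2$. To each $n\in(\sqrt x,x]$ we attach a labelled forest of depth at most $k$. Its roots are the prime factors of $n$, and the children of a vertex labelled $q$ are the prime factors of $q+h$, in both cases with multiplicity.

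\step{Exceptional integers.}
For every $m$, the sum of $1/q$ over the primes $q\le x$ with $m\mid q+h$ is $O(L/m)$. By iteration, there are $O(xL^{k+1}/m)$ integers $n\le x$ for which $m$ divides $n$, or divides $q+h$ for some label $q$. Moreover,
\[
 \sum_{m\le2x,\ \Omega(m)>T}\frac1m\le(3/2)^{-T}\prod_{\ell\le2x}\Bigl(1-\frac{3}{2\ell}\Bigr)^{-1}\ll(3/2)^{-T}L^2.
\]
After discarding $O(x/L^k)$ integers, we may therefore assume that $\Omega(n)\le T$ and that $\Omega(q+h)\le T$ for every label $q$.

Suppose that two vertices of the same depth carry the same label $q$. The paths leading to them separate at two roots or at two siblings, with labels $q_1,q_2$ say. Then $q_1q_2$ divides $n$ or some $q'+h$. Given $q$, the sum of $1/q_i$ over the possible values of $q_i$ is $O(L^k/q)$. Hence this happens for $O(xL^{3k+1}/q^2)$ integers $n$. So we may also assume that the labels exceeding $z_0=e^T$ are distinct at each depth.

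\step{The forest describes the iterates.}
Put $z_{j+1}=z_j^{4T^{k+1}}$, and let $v_j$ be the product of the labels $>z_j$ at depth $j$. We claim that $n_j=u_jv_j$ for $j\le k$, where $u_j\le z_{j+1}^{1/2}$ has no prime factor $>z_j$. This is clear for $j=0$. If it holds for $j$, then
\[
 n_{j+1}=f(u_j)\prod_{q\mid v_j}(q+h),\qquad f(u_j)\le u_j^2\le z_{j+1}.
\]
The last product consists of $v_{j+1}$ and at most $T^{k+1}$ labels not exceeding $z_{j+1}$. This proves the claim. With $z=z_k$ we have $\log z=(\log L)^{O(1)}$, and every label $q>z$ at a depth $j\le k-2$ satisfies $q+h\mid n_{j+1}$.

\step{Sieving.}
If $n$ is counted by $N_f(k,K,x)$, then
\[
 \prod_{\ell\mid n_0\cdots n_{k-1}}(1+1/\ell)\le\prod_{j<k}(n_{j+1}/n_j)^h\le K.
\]
Fix $\varepsilon>0$ and a constant $w$ that is large in terms of $K$ and $\varepsilon$. The set $\mathcal E$ of odd primes $\ell\le w$ not dividing $n_0\cdots n_{k-1}$ then satisfies $\prod_{\ell\in\mathcal E}(1-1/(\ell-1))\le\varepsilon$. There are $O(1)$ possibilities for $\mathcal E$, and we fix one. Let $\mathcal M$ be the set of $m\le2x$ all of whose prime factors $q>z$ satisfy $q\not\equiv-h\pmod\ell$ for every $\ell\in\mathcal E$. Mertens' theorem for progressions gives $\sum_{m\in\mathcal M}1/m\ll L^\varepsilon\log z$.

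Write $n=m_0q_0$ and $q_{j-1}+h=m_jq_j$ for $1\le j\le k-2$, where $q_j$ is always the largest prime factor. Then all $m_j$ lie in $\mathcal M$. Also
\[
 \log q_{k-2}\gg L/T^{k-1},\qquad q_{k-2}\le X\coloneqq2^kx/(m_0\cdots m_{k-2}).
\]
Given the $m_j$, the primes $q_0,\dots,q_{k-2}$ are values of $k-1$ pairwise non-proportional linear forms in $q_{k-2}$, with coefficients $O(x)$. By~\eqref{eq:sieve} there are $\ll XL^{1-k}(\log L)^{O(1)}$ choices for $q_{k-2}$. Summing over the $m_j$ gives
\[
 N_f(k,K,x)\ll xL^{(k-1)(\varepsilon-1)}(\log L)^{O(1)}.
\]
As $\varepsilon$ is arbitrary, the proof is complete.\qed

\section{Notation and auxiliary results}\label{sec:aux}
\subsection{Notation}
We write $n\sim N$ for $N<n\le2N$, $\e(\theta)=e^{2\pi i\theta}$, and $\tau$ for the divisor function. We often use that $\tau(n)=L^{o(1)}$ when $n\le L^{O(1)}$. For a matrix, $\|\cdot\|$ is the operator norm. The coordinate projection onto a set $S$ of indices is $\Pi_S$, and $A_S=\Pi_SA\Pi_S$.

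\subsection{Auxiliary results}
The first lemma collects standard estimates. The second is the source of the main saving in Theorem~\ref{thm:variance}.

\begin{lem}\label{lem:standard}
Fix $A\ge1$. Let $q\le L^A$ and $r\in\ZZ$.
\begin{enumerate}
\item If $x^{1/20}\le y\le x^3$, then $\sum_{n\le y,\ n\equiv r\,(q)}\tau(n)^2\ll_AyL^4/q$.
\item If $x^{1/20}\le N\le x$ and $|\xi|\le2x^3$, then, with an absolute constant $\eta>0$,
\[
 \sum_{\substack{n\sim N\\ n\equiv r\,(q)}}\mu(n)n^{i\xi}\ll_A\frac N{L^A},\qquad
 \sum_{n\sim N}n^{i\xi}\ll\frac N{1+|\xi|}+\frac N{x^\eta}.
\]
\item We have $\int_{-T}^T|\sum_{n\le N}a_nn^{i\xi}|^2\,d\xi\ll(T+N)\sum|a_n|^2$ for $T\ge1$. The same holds for a sum over $1$-separated points of $[-T,T]$, with an extra factor $\log2N$.
\item If $|\theta-b/m|\le m^{-2}$ with $\gcd(b,m)=1$, and $J,J'\ge1$, then the matrix $(\e(\theta jj'))_{|j|\le J,\,|j'|\le J'}$ has squared norm $\ll(JJ'/m+J+J'+m)\log2m$.
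\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from Shiu's theorem~\cite{Sh} after extracting $\gcd(q,r)$. The first bound in (2) is the usual consequence of Siegel's theorem and the Vinogradov--Korobov zero-free region; compare~\cite[\S2]{MRT}. The second follows from van der Corput's derivative tests. For these tests, and for (3) and (4), see~\cite[Chapters~8, 9 and~13]{IK}.
\end{proof}

The next lemma is a block version of known bounds for random submatrices, with the same proof; compare~\cite{RV,CD}.

\begin{lem}\label{lem:random}
Let $A$ be a real symmetric matrix indexed by a finite set $\cV$. Suppose that $\cV$ is partitioned into groups $\cV_p$ with $A_{\cV_p}=0$, and that each group is partitioned into blocks. Independently for each $p$, let $S_p$ be either empty or a block in $\cV_p$, each block being chosen with probability at most $\delta$. Put $S=\bigcup_pS_p$. Then, for $r\ge\max\{1,\log|\cV|\}$,
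\[
 (\EE\|A_S\|^{2r})^{1/2r}\ll\delta\|A\|+\sqrt{r\delta}\,\max_T\|A\Pi_T\|+r\max_{T,T'}\|\Pi_TA\Pi_{T'}\|,
\]
where $T$ and $T'$ run over the blocks.
\end{lem}
\begin{proof}
Let $X_p$ be independent positive semidefinite matrices of order $|\cV|$ with $\|X_p\|\le b$, and put $m=\|\sum\EE X_p\|$. The matrix Chernoff inequality~\cite[Theorem~1.1]{Tr} gives
\[
 \Pr\Bigl(\Bigl\|\sum X_p\Bigr\|\ge y\Bigr)\le|\cV|e^{-y/b}\qquad(y\ge e^2m).
\]
So the $L^r$ norm of $\|\sum X_p\|$ is $O(m+rb)$. For a set $I$ of groups put $S_I=\bigcup_{p\in I}S_p$. Taking $X_p=G\Pi_{S_p}G^*$ for a fixed matrix $G$, we obtain
\begin{equation}\label{eq:chernoff}
 (\EE\|G\Pi_{S_I}\|^{2r})^{1/2r}\ll\sqrt\delta\,\|G\|+\sqrt r\,\max_T\|G\Pi_T\|.
\end{equation}
Since $A_{\cV_p}=0$, the matrix $A_S$ is four times the average of $\Pi_{S_I}A\Pi_{S_{I^c}}$ over all $I$. Fix $I$, condition on $S_I$, and apply~\eqref{eq:chernoff} to $G=\Pi_{S_I}A$ and $S_{I^c}$. This leaves $\sqrt\delta\,\|A\Pi_{S_I}\|+\sqrt r\max_T\|\Pi_TA\Pi_{S_I}\|$. Now apply~\eqref{eq:chernoff} to $G=A$ and to $G=\Pi_TA$. The maximum over $T$ costs a factor $|\cV|^{1/2r}\ll1$.
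\end{proof}

\section{Proof of Theorem~\ref{thm:variance}}
In this section $k$ is a summation variable, and implied constants may depend on $h$ and $C$. The theorem reduces to the following estimate, in which the trivial bound is about $XPZ$.

\begin{prop}\label{prop:det}
Let $B$ be a large absolute constant. Suppose that $L\le Z$ and $Z^B\le P\le L^C$, and let $\cP$ and $\cD$ be as in Theorem~\ref{thm:variance}. Let $x^{1/20}\le M,N\le x$ and $X=MN$. Let $\alpha,\alpha'$ be supported on $(M,2M]$ and $\beta,\beta'$ on $(N,2N]$, all bounded by $1$ in modulus. Suppose that on $(M,2M]$ the sequence $\alpha$ equals $\mu$ times a $1$-bounded function of period at most $L^C$. Put $F=\alpha*\beta$ and $F'=\alpha'*\beta'$. For a function $\kappa$ on $\ZZ$, define
\[
 \Sigma(\kappa)=\sum_{\substack{p,p'\in\cP\\ p\ne p'}}\ \sum_{\substack{d,d'\in\cD\\ \gcd(d,d')=1}}\ \sum_{k,k'}F(k)F'(k')\,\kappa\bigl(pd(k-h)-p'd'(k'-h)\bigr).
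\]
If $\delta_0$ is the indicator function of $\{0\}$, then $\Sigma(\delta_0)\ll XPZ^{1/2}L^2$.
\end{prop}

\subsection{Reduction to Proposition~\ref{prop:det}}
The terms with $s\le\sqrt x$ are negligible. Put $U=x^{1/20}$. For $k>U$, Vaughan's identity can be written as
\[
 \Lambda(k)=\sum_{r\mid k}(\lambda_1(r)\log k+\lambda_2(r))+(\mu_{>U}*\Lambda_{>U}*1)(k),
\]
where $\lambda_1=\mu_{\le U}$ and $\lambda_2=-\mu_{\le U}\log-\mu_{\le U}*\Lambda_{\le U}$.

\step{The first term.}
It equals $\sum_{q\le U^2}(\hat\lambda_1(q)\log k+\hat\lambda_2(q))c_q(k)$, where
\[
 \hat\lambda_i(q)=\sum_{r\equiv0\,(q)}\lambda_i(r)/r\ll L^2/q.
\]
For $q\le R$ and any fixed $A$, the prime number theorem gives
\[
 \sum_{\substack{r\le U\\ q\mid r}}\frac{\mu(r)}r\ll L^{-A},\qquad
 -\sum_{\substack{r\le U\\ q\mid r}}\frac{\mu(r)\log r}r=\frac{\mu(q)}{\varphi(q)}+O(L^{-A}).
\]
The first bound also disposes of $\mu_{\le U}*\Lambda_{\le U}$. So the terms $q\le R$ contribute $\Lambda_R(k)+O(L^{-A})$ for every $A$.

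Let $G_i=\sum_{R<q\le U^2}\hat\lambda_i(q)c_q$, and let $a=pd$ and $a'=p'd'$. Write $q=q_1q_2$, where $q_1$ is composed of primes dividing $a$ and $\gcd(q_2,a)=1$. Factor $q'=q_1'q_2'$ in the same way with respect to $a'$. As $\gcd(a,h)=1$, we have $c_q(as+h)=\mu(q_1)c_{q_2}(as+h)$. Hence the mean over $s$ of $c_q(as+h)c_{q'}(a's+h)$ vanishes unless $q_1\mid a$, $q_1'\mid a'$ and $q_2=q_2'$. In that case it is at most $\gcd(q_2,h(a-a'))$ in modulus. Using $q_1q_2>R$ when $a\ne a'$, we find for $S'\le S$ that
\[
 \sum_{s\le S'}G_i(as+h)G_j(a's+h)\ll SL^6(R^{-1}+1_{a=a'})+L^4U^8.
\]
The factors $\log k$ are removed by partial summation. So the terms $q>R$ contribute $O(SL^8(PZ)^2/Z)$ to the mean square.

\step{The second term.}
By dyadic decomposition it is a sum of $O(L^2)$ functions of the shape $2L\cdot F$. Here $F$ is real and as in Proposition~\ref{prop:det}, and $X\ll SPZ$. For each of them we extend the sum to all integers $s$ and expand the square. This gives
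\[
 \sum_{p,p',d,d'}\ \sum_sF(p'd's+h)F(pds+h).
\]
Each inner sum is $O(XL^4/(PZ))$, by Cauchy--Schwarz and Lemma~\ref{lem:standard}\,(1). So the terms with $p=p'$ or $\gcd(d,d')>Z^{1/3}$ contribute $O(XPZ^{2/3}L^4)$.

Now fix $g=\gcd(d,d')\le Z^{1/3}$, let $p\ne p'$, and write $d=gd_1$, $d'=gd_1'$. The pairs $(k,k')=(p'd's+h,pds+h)$ are exactly the solutions of
\[
 pd_1(k-h)=p'd_1'(k'-h),\qquad k\equiv h\pmod g.
\]
We detect the congruence by an average over the characters modulo $g$, which we absorb into $\alpha$ and $\beta$. Proposition~\ref{prop:det}, with $Z/g$ in place of $Z$, bounds these terms by $O(XP(Z/g)^{1/2}L^2)$. The sum over $g$ is $O(XPZ^{2/3}L^2)$.

Altogether the mean square is $O(S(PZ)^2Z^{-1/3}L^{10})$. Theorem~\ref{thm:variance} follows, since $Z\ge L^B$.

\medskip
It remains to prove Proposition~\ref{prop:det}. Put $Q=Z^6$ and $H=\lfloor P/Q^2\rfloor$, and define
\[
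 \nu(t)=H^{-2}\max\{H-|t|,0\}\sum_{q\le Q}c_q(t),\qquad\kappa=\delta_0-\nu.
\]
Both functions are even and supported on $|t|<H$. We have $\nu(t)\ll Q^4/P$ and $\sum_t|\kappa(t)|\ll Q^2$. We bound $\Sigma(\nu)$ and $\Sigma(\kappa)$ separately.

\subsection{Bounding $\Sigma(\nu)$}
This is a problem on short sums, which we treat as in Matom\"aki and Radziwi\l\l~\cite{MR}. We first restore the terms $p=p'$. They force $d(k-h)=d'(k'-h)$, so they contribute $O(XZ^2Q^4L^4)$, which is negligible. The completed sum consists of $O(Z^2Q^2)$ terms $H^{-2}\int G(y)G'(y)\,dy$. Here, for some $d$ and some fraction $b/q$ with $q\le Q$,
\[
 G(y)=\sum_{y<pd(k-h)\le y+H}F(k)\,\e\bigl(bpd(k-h)/q\bigr),
\]
the sum being over $p$ and $k$, and $G'$ is defined similarly.

An integer of size $x^{O(1)}$ has $O(L)$ prime factors. So Cauchy--Schwarz gives, for $H_1\ge1$,
\begin{equation}\label{eq:shorttrivial}
 \int\Bigl(\sum_{k\le4X,\ |pd(k-h)-y|\le H_1}\tau(k)\Bigr)^2dy\ll H_1^2PXL^5.
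\end{equation}
In particular $\int|G'|^2\ll H^2PXL^5$. We shall prove that
\begin{equation}\label{eq:short}
 \int|G(y)|^2\,dy\ll H^2PXQ^{-10}.
\end{equation}
This gives $\Sigma(\nu)\ll XP$.

Split $\cP$ into sets $\cP'$, each lying in one class modulo $q$ and in an interval $(p_0,p_0+PQ^{-9}]$. Split $\alpha$ into classes modulo $q$, and absorb the additive character into $\beta$. This divides $G$ into $O(Q^{11})$ pieces. For one piece, put $\delta=1/(XQ^9)$ and
\[
 \gamma_r=\sum_{pmn=r,\ p\in\cP'}\alpha_m\beta_n,\qquad
 D(v)=\frac1\delta\sum_{v<\log r\le v+\delta}\gamma_r.
\]
We replace the piece by $\int_{J(y)}D(v)\,dv$, where $J(y)=\{v:y<d(e^v-hp_0)\le y+H\}$. This alters the weight of $(p,m,n)$ only if $pd(mn-h)$ is within $O(HQ^{-6})$ of $y$ or $y+H$. By~\eqref{eq:shorttrivial}, the error from all the pieces together is acceptable in~\eqref{eq:short}.

The part of $J(y)$ in the support of $D$ has measure $O(H/(PX))$. Each $v$ lies in $J(y)$ for a set of $y$ of measure $H$. By Cauchy--Schwarz and Plancherel's theorem, \eqref{eq:short} therefore follows from
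\begin{equation}\label{eq:mellin}
 \int|\hat\gamma(\xi)|^2\min\{1,(\delta\xi)^{-2}\}\,d\xi\ll(PX)^2Q^{-32}.
\end{equation}
Here $\hat\gamma(\xi)=\sum\gamma_rr^{i\xi}=\hat\pi(\xi)\hat\alpha(\xi)\hat\beta(\xi)$, with $\hat\pi(\xi)=\sum_{p\in\cP'}p^{i\xi}$.

Put $T=XQ^{60}$. The range $|\xi|>T$ is acceptable by Lemma~\ref{lem:standard}\,(3), applied dyadically to $\hat\gamma$. The $\xi\in[-T,T]$ with $|\hat\pi(\xi)|\le PQ^{-50}$ contribute $\ll P^2Q^{-100}TXL^4$, by the same lemma applied to $\hat\alpha\hat\beta$.

The remaining integral is $\ll P^2\sum_{\xi\in\cT}|\hat\alpha(\xi)\hat\beta(\xi)|^2$ for some $1$-separated set $\cT\subset[-T,T]$ on which $|\hat\pi|>PQ^{-50}$. Apply Lemma~\ref{lem:standard}\,(3) to $\hat\pi^j$, with $j=\lceil\log T/\log P\rceil$. This gives
\[
 |\cT|\ll L\,j!\,2^jQ^{100j}\le LQ^{101}T^{606/B}\ll x^\eta
\]
if $B$ is large. By duality and Lemma~\ref{lem:standard}\,(2),
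\[
 \sum_{\xi\in\cT}|\hat\beta(\xi)|^2\ll N\max_{\xi\in\cT}\sum_{\xi'\in\cT}\Bigl|\sum_{n\sim N}n^{i(\xi-\xi')}\Bigr|\ll N^2L.
\]
The same part of the lemma gives $\hat\alpha(\xi)\ll_AML^{-A}$ for every $A$. Since $Q\le L^C$, this proves~\eqref{eq:mellin}.

\subsection{Bounding $\Sigma(\kappa)$}
From now on we use only that the coefficients are bounded. By the symmetry of convolution we may assume that $M\le N$. Write $k=mn'$ and $k'=m'n$, where $m,m'\sim M$ and $n,n'\sim N$.

\step{Step 1: large common factors.}
We discard the terms with $g=\gcd(pm,n)>Q^4$. Fix $p,p',d,d'$ and the argument $t$ of $\kappa$. Then $pdk-p'd'k'=t'$, where $t'=t+h(pd-p'd')$. By Lemma~\ref{lem:standard}\,(1), the sum of $\tau(k)\tau(k')$ over the solutions is $O(XL^4/(PZ))$.

If $p\mid t'$, then $p'$ is determined by $t,p,d,d'$. These terms contribute $O(XQ^2ZL^4)$.

If $p\nmid t'$, then $t'\ne0$ and $g\mid t'$, so $p\nmid g$. Hence $g$ divides $k$ and $k'$. For each of the $O(L)$ divisors $g$ of $t'$, this improves the bound by a factor $g$. These terms contribute $O(XPZL^5/Q^2)$.

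The terms with $\gcd(p'm',n')>Q^4$ are treated in the same way. Let $\Sigma^\circ$ be what remains. Then $\Sigma(\kappa)=\Sigma^\circ+O(XP)$.

\step{Step 2: a matrix.}
A \emph{point} is a pair $\bz=(u,n)$ of integers with $PM<u\le4PM$, $n\sim N$ and $\gcd(u,n)\le Q^4$. It defines a norm on $\RR^2$ by
\[
 |\by|_\bz=\max\{|y_2|/N,\ |\det(\bz,\by)|/P\}.
\]
Call $\bz$ \emph{regular} if $|\by|_\bz\ge P^{-3/4}$ for all non-zero $\by\in\ZZ^2$. Put $\varpi(\bz)=1$ for regular points and $\varpi(\bz)=P^{-1/8}$ for the others.

If $(pm,n)$ is irregular, then $n\mid pmy_2-j$ for some $0<y_2<NP^{-3/4}$ and $|j|<P^{1/4}$. For given $p$, the number of such $(m,n)$ with $m\sim M$ is at most
\begin{equation}\label{eq:irregular}
 \sum_{|j|<P^{1/4}}\ \sum_{l\le2XP^{-3/4}}\tau(l)\tau(pl-j)\ll XP^{-1/2}L^4.
\end{equation}

A \emph{vertex} is a triple $(p,w,\bz)$, where $p\in\cP$, $w\mid E$ and $\bz$ is a point. Its \emph{vector} is $\bv=(wu,n)$. Given two vertices $(p,w,\bz)$ and $(p',w',\bz')$, write $w/w'=d/d'$ in lowest terms and put
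\begin{equation}\label{eq:t}
 t=dun'-d'u'n-h(pd-p'd')=\frac{\det(\bv,\bv')-h(pw-p'w')}{\gcd(w,w')}.
\end{equation}
Let $A$ be the symmetric matrix whose entry at this pair is
\[
 \varpi(\bz)\varpi(\bz')\tau(dd')\kappa(t)
\]
if $p\ne p'$ and $d,d'\in\cD$, and zero otherwise. Note that $\tau(dd')\le L$.

A vertex is \emph{active} if $p\mid u$. At an active vertex with $u=pm$ put $\Phi=\alpha_m\beta'_n/\varpi(\bz)$ and $\Phi'=\alpha'_m\beta_n/\varpi(\bz)$. At the other vertices put $\Phi=\Phi'=0$. Each coprime pair $d,d'\in\cD$ arises from exactly $\tau(E)/\tau(dd')$ pairs $w,w'$. Together with~\eqref{eq:irregular}, this gives
\begin{equation}\label{eq:lift}
 \tau(E)\Sigma^\circ=\Phi^{\mathsf T}A\Phi',\qquad\|\Phi\|_2^2+\|\Phi'\|_2^2\ll\tau(E)PX.
\end{equation}

The \emph{slope} of a vertex is $\log(wu/n)$. A non-zero entry of $A$ has $|dun'-d'u'n|\ll PZ$, so the two slopes differ by at most $C_0/X$ for a constant $C_0$. A \emph{window} is the set of vertices with slope in $[iC_0/X,(i+2)C_0/X)$, for some $i\in\ZZ$.

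The vertices with a given $p$ form a group. Their vectors are non-zero modulo $p$, because $\gcd(u,n)<p$. We divide the group into \emph{blocks} according to the line in $\mathbb F_p^2$ that is spanned by $\bv$.

\step{Step 3: three norm bounds.}
We claim that the restriction of $A$ to any window, again denoted by $A$, satisfies
\begin{equation}\label{eq:norms}
 \|A\|\ll P,\qquad\|A\Pi_T\|\ll L(PZ)^{1/2},\qquad\|\Pi_TA\Pi_{T'}\|\ll L
\end{equation}
for all blocks $T,T'$.

We use Schur's test. Suppose that in each row of a symmetric matrix the moduli of the entries sum to at most $D$ in total, and to at most $b$ over any one block. Then the three norms are at most $D$, $\sqrt{Db}$ and $b$.

Write $A=A_0+A_1+A_2$. Here $A_0$ contains the entries that involve an irregular point, while $A_1$ and $A_2$ contain the contributions of $\delta_0$ and of $-\nu$ to the other entries. Fix a row $(p,w,\bz)$ and one of the $O(Z^2)$ pairs $d,d'$. Then $w'$ is fixed, and we describe $\bz'$ by
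\[
 \by=(d'u',dn'),\qquad\text{so that}\qquad\det(\bz,\by)=t+h(pd-p'd').
\]
For a non-zero entry we have $|\by|_\bz\ll Z$.

\smallskip
(a) \emph{The matrix $A_0$.} Given $p'$ and $t$, the possible $\by$ differ by multiples of $\bz/\gcd(u,n)$. So there are $O(ZQ^4)$ of them. Hence $b\ll P^{-1/8}LZ^3Q^6\ll1$ and $D\ll P$.

\smallskip
(b) \emph{Lattice points.} Let $\bz$ be regular. The unit ball of $|\cdot|_\bz$ has area $\asymp P$. So a reduced basis of $\ZZ^2$ has norms $\lambda_1\le\lambda_2$ with $\lambda_1\lambda_2\asymp1/P$ and $\lambda_1\ge P^{-3/4}$. In this basis, the $\by$ with $|\by|_\bz\ll Z$ lie in a box $|j_1|\le J_1$, $|j_2|\le J_2$, where
\begin{equation}\label{eq:box}
 J_1J_2\asymp PZ^2,\qquad P^{1/4}\ll J_1,J_2\ll ZP^{3/4}.
\end{equation}
A coset of a sublattice of index $j\le P^{1/4}$ has $O(PZ^2/j)$ points in the box, since the sublattice contains $j\ZZ^2$. A sublattice of prime index $p'>P$ has $O(P^{3/4}Z^2)$ points in it, since one coordinate determines the other modulo $p'$.

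\smallskip
(c) \emph{The matrix $A_2$.} A block confines $\by$ to a sublattice of index $p'$. By (b), we have $b\ll LZ^4Q^4P^{-1/4}$ and $D\ll LZ^4Q^4P$. Thus $b\ll1$ and $Db\ll P$.

\smallskip
(d) \emph{The matrix $A_1$.} If $t=0$, then $un'\equiv hp\pmod{d'}$. As $\gcd(hp,d')=1$, this determines $n'$ modulo $d'$. So $\by$ lies in a coset of $d'\ZZ\times dd'\ZZ$, and $\by$ determines $p'$. By (b), we have $D\ll LZ^2\cdot P/Z=LPZ$.

Next we show that a row of $A_1$ has at most one non-zero entry in each block. Take two such entries, at vertices with prime $p'$, divisors $w_i'=wd_i'/d_i$ and vectors $\bv_i'$, where $i=1,2$. By~\eqref{eq:t},
\[
 \det(\bv,\bv_i')=h(pw-p'w_i')\equiv hpw\not\equiv0\pmod{p'}.
\]
The two vectors span the same line modulo $p'$, so they are congruent. Thus $\bx=(\bv_1'-\bv_2')/p'$ is integral, and $\det(\bv,\bx)=h(w_2'-w_1')\ll w$. Since $w\mid d_iw_i'$, the vector $\by_0=d_1d_2(x_1/w,x_2)$ is integral too. It satisfies $|\by_0|_\bz\ll Z^2/P$. By regularity $\by_0=0$, whence $\bv_1'=\bv_2'$ and $w_1'=w_2'$. So $b\le L$.

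\smallskip
This proves the last two bounds in~\eqref{eq:norms}, and the first one for $A_0$. For $A_1+A_2$ we need cancellation.

\smallskip
(e) \emph{The norm of $A_1+A_2$.} Deleting the entries with $p=p'$ from a matrix at most doubles its norm, so we may ignore the condition $p\ne p'$. For fixed $d,d'$, the map $w\mapsto w'$ is injective. It is therefore enough to fix $w,w'$ as well, and to show that the matrix
\[
 \kappa\bigl(\det(\bz,\by)-hpd+hp'd'\bigr),
\]
with rows $(p,\bz)$ and columns $(p',\by)$, has norm $O(PZ^2L/Q)$. Indeed, $LZ^2\cdot PZ^2L/Q\le P$.

Put $\hat\kappa(\theta)=\sum_t\kappa(t)\e(-t\theta)$, and let $K_\theta$ be the matrix $(\e(\theta\det(\bz,\by)))_{\bz,\by}$. By Fourier inversion, and Parseval's identity in $p$ and $p'$, the norm in question is at most $\sup_\theta|\hat\kappa(\theta)|\,\|K_\theta\|$.

Fix one regular point $\bz_0$ among the rows. Since we are in a window, all $\bz$ and all $\by$ have $|\cdot|_{\bz_0}$-norm $O(Z)$. They therefore lie in a box~\eqref{eq:box}, in whose coordinates the determinant is $\pm(j_1j_2'-j_2j_1')$. So $K_\theta$ is a submatrix of a tensor product of two matrices as in Lemma~\ref{lem:standard}\,(4). Choose a reduced fraction $b/q$ with $q\le P/Q$ and $|\theta-b/q|\le Q/(qP)$. Then
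\[
 \|K_\theta\|\ll\begin{cases}PZ^2L/Q&\text{if }q>Q,\\ PZ^2&\text{always.}\end{cases}
\]
On the other hand,
\[
 \hat\kappa(\theta)=1-\sum_{a}\Psi(\theta-a),\qquad\Psi(\theta)=\Bigl(\frac{\sin\pi H\theta}{H\sin\pi\theta}\Bigr)^2,
\]
where $a$ runs over the reduced fractions modulo $1$ with denominator at most $Q$. These are $Q^{-2}$-separated, so all but the nearest contribute $O(Q^6/H^2)$ in total. Hence $\hat\kappa(\theta)\ll1$ always. If $q\le Q$, then $\hat\kappa(\theta)\ll(HQ/P)^2+Q^6/H^2\ll Q^{-2}$. This completes the proof of~\eqref{eq:norms}.

\step{Step 4: the active vertices form a random sample.}
For each non-empty window, choose one of its vertices. Then choose $\gamma\in\mathrm{SL}_2(\ZZ)$ whose first column $\mathbf g$ is the primitive vector in the direction of the vector of that vertex, and which has $0\le\gamma_{12}<\gamma_{11}$. We have
\begin{equation}\label{eq:gamma}
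 M\le\gamma_{11}\le X_0\coloneqq\lfloor4EPM\rfloor,\qquad0<\gamma_{21}\le2N.
\end{equation}
For a vector $\bv$ of the window put $\bj=\gamma^{-1}\bv$. Then $j_2=\det(\mathbf g,\bv)\ll EP$ and $j_1=(v_1-\gamma_{12}j_2)/\gamma_{11}\ll EP$. In particular, a window has $(EP)^{O(1)}$ vertices.

The point of a vertex is irregular if and only if some non-zero $\bx\in w\ZZ\times\ZZ$ has $|x_2|<NP^{-3/4}$ and $|\det(\bv,\bx)|<wP^{1/4}$. Such an $\bx$ has $|x_1|\le v_1$, and
\[
 v_2\det(\mathbf g,\bx)=g_2\det(\bv,\bx)+x_2\det(\mathbf g,\bv).
\]
So the coordinates of $\gamma^{-1}\bx$ are also $O(EP)$.

The \emph{type} of the window is the set of its triples $(p,w,\bj)$, with the regular ones marked. By~\eqref{eq:t}, the type determines the matrix $A$ on the window, and it also determines the blocks.

There are only $(EP)^{O(1)}$ types. To see this, note that $\gamma$ modulo $E$ determines the lattices $\gamma^{-1}(w\ZZ\times\ZZ)$. These in turn determine $\gcd(u,n)$, as the content of $\bj$ in the relevant lattice. Let $\log\lambda^\pm$ be the ends of the interval of slopes. All other conditions defining the type are decided by the inequalities
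\begin{gather*}
 wPM<(\gamma\bj)_1\le4wPM,\qquad N<(\gamma\bj)_2\le2N,\qquad|(\gamma\bj)_2|<NP^{-3/4},\\
 \lambda^-(\gamma\bj)_2\le(\gamma\bj)_1<\lambda^+(\gamma\bj)_2,
\end{gather*}
for $w\mid E$ and $\bj\ll EP$. They form a fixed list of $(EP)^{O(1)}$ affine inequalities in eight real numbers, namely the entries of $\gamma$ and the numbers $\gamma_{1i}-\lambda^\pm\gamma_{2i}$. Since $m$ affine functions on $\RR^8$ have $O(m^8)$ sign patterns, the assertion follows.

Fix a type $\cV$. For $\ba\in\ZZ^2$, let $S(\ba)$ be the set of $(p,w,\bj)\in\cV$ with $\ba\not\equiv0$ and $\ba\cdot\bj\equiv0\pmod p$. In a window of this type, the active vertices are exactly $S(\gamma_{11},\gamma_{12})$.

Let $r=\lceil\sqrt L\rceil$. Since $\log(EP)\ll L^{1/4}$, we have $r\ge\log|\cV|$. Suppose first that $\ba$ is uniformly distributed modulo $\prod_{p\in\cP}p$. Then Lemma~\ref{lem:random} applies with $\delta=1/P$, and~\eqref{eq:norms} gives
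\[
 \EE\operatorname{tr}(A_{S(\ba)}^{2r})\le|\cV|\,Y^{2r},\qquad Y=C_1L^2Z^{1/2},
\]
for a constant $C_1\ge1$. The trace is a sum of $|\cV|^{2r}$ terms. Each is at most $O(L)^{2r}$ in modulus and depends on $\ba$ only modulo an integer $\le(2P)^{2r}$. If we average over $\ba\in[0,X_0]^2$ instead, the mean therefore changes by at most $\exp(O(L^{3/4}))/X_0\le1$. By Markov's inequality, the proportion of these $\ba$ with $\|A_{S(\ba)}\|>eY$ is at most $(|\cV|+1)e^{-2r}$.

Call a window \emph{exceptional} if the restriction of $A$ to its active vertices has norm greater than $eY$. The first row of $\gamma$ determines $\gamma_{21}$ modulo $\gamma_{11}$, and $\mathbf g$ determines the window up to two choices. By~\eqref{eq:gamma}, a given first row thus belongs to $O(N/M)$ windows. Summing over the types, we find at most
\[
 (EP)^{O(1)}e^{-2r}X_0^2N/M\le(EP)^{O(1)}e^{-2r}X
\]
exceptional windows.

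Finally, split $\Phi^{\mathsf T}A\Phi'$ according to the intervals $[iC_0/X,(i+1)C_0/X)$ containing the two slopes. Only equal or adjacent intervals occur, and each such pair lies in a window. An exceptional window contributes at most $(EP)^{O(1)}$, so these contribute $O(X)$ in total. The others contribute $O(Y\|\Phi\|_2\|\Phi'\|_2)$, by Cauchy--Schwarz. Now~\eqref{eq:lift} gives $\Sigma^\circ\ll XPZ^{1/2}L^2$. This proves Proposition~\ref{prop:det}, and with it Theorem~\ref{thm:variance}.\qed

\section{Proof of Theorem~\ref{thm:chains}}
Choose pairwise disjoint finite subsets of $(1/5,1/4)$ whose sums $z_1,\dots,z_k$ satisfy
\[
 z_k\ge2B+11(k+4),\qquad z_i\ge100z_{i+1}\quad(i<k).
\]
Let $\Theta_i$ consist of the $i$-th of these sets and the number $2Bz_i$. Put $R_i=L^{z_i}$ and $\Sigma_i=\sum_{\theta\in\Theta_i}\theta$, so that $|\cA_i|=L^{\Sigma_i-o(1)}$. The set $\cA_i$ is a disjoint union of $O(1)$ product sets $\cP\cdot\cD$ as in Theorem~\ref{thm:variance}, with $h=h_i$, $Z\asymp R_i$ and $Z\le R_i$.

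\subsection{Replacing the primes by their models}
We replace $\Lambda(s_i)$ by $\Lambda_{R_i}(s_i)$ for $i=k,k-1,\dots,1$ in turn. The error at step $i$ is
\[
 \EE_\ba\sum_{n\in\cN}\ \prod_{1\le j<i}\Lambda(s_j)\cdot(\Lambda-\Lambda_{R_i})(s_i)\cdot\prod_{j>i}\Lambda_{R_j}(s_j).
\]
Fix $a_{i+1},\dots,a_k$, and put $Y=\prod_{j>i}R_j\le R_i^{1/99}$. The last product is then a linear combination of functions $\e(bs_i/q)$ with $q\le Y$, and the moduli of the coefficients sum to at most $Y$. For one such function, split $\cP$ and $\cD$ into classes modulo $q$. On each of the at most $Y^2$ resulting product sets, $\e(bs_i/q)$ depends only on $s_{i-1}$.

Now collect the tuples $(n,a_1,\dots,a_{i-1})$ according to the value $s=W_is_{i-1}(n)$. It lies in $[1,S]$ for some $S\asymp xL^{\Sigma_1+\dots+\Sigma_{i-1}}$. Their total weight $\sum\prod_{1\le j<i}\Lambda(s_j)$ at a given $s$ is $O(L^k)$. Indeed, $s_{j-1}$ divides $s_j-h_j$, these two numbers determine $a_j$, and $\sum_{m\mid l}\Lambda(m)=\log l$. Moreover, $s_1$ determines $n$, as $n$ has no small prime factors.

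By Cauchy--Schwarz and Theorem~\ref{thm:variance}, the error at step $i$ is
\[
 \ll\frac{Y^3L^k\,SL^{\Sigma_i}R_i^{-1/8}}{|\cA_1|\cdots|\cA_i|}\ll xL^{k+1}R_i^{-1/11}\le xL^{-3}.
\]
Since $\cN$ is well distributed, we conclude that
\begin{equation}\label{eq:truncated}
 \EE_\ba\sum_{n\in\cN}\prod_{i=1}^k\Lambda(s_i(n))=|\cN|\bigl(\EE_\ba\fS^*(\ba)+o(1)\bigr).
\end{equation}
Here $\fS^*(\ba)$ is the mean of the periodic function $\prod_i\Lambda_{R_i}(s_i(n))$ over the reduced residues $n$.

\subsection{The singular series}
For $I\subseteq\{1,\dots,k\}$ put
\[
 \gamma_\ell(I)=\frac1{\ell-1}\sum_{n\in\mathbb F_\ell^\times}\prod_{i\in I}\frac{-c_\ell(s_i(n))}{\ell-1}.
\]
Then $\fS^*(\ba)$ is the sum of $\prod_\ell\gamma_\ell(\{i:\ell\mid q_i\})$ over squarefree $q_i\le R_i$. Since $\sum_I\gamma_\ell(I)=(1-\rho(\ell)/\ell)(1-1/\ell)^{-k-1}$, the unrestricted sum is $\fS(\ba)$.

For $1\le i\le j\le k$, let $b_{ij}$ be the value that~\eqref{eq:forms} gives to $s_j$ when $s_{i-1}=0$. It is non-zero for large $x$, and it depends only on $a_{i+1},\dots,a_j$. Put $\Delta=\prod_iW_ia_i\prod_{i\le j}|b_{ij}|$, so that $1\le\Delta\le L^{O(1)}$. Call $\ba$ \emph{degenerate} if some $s_j$ vanishes identically modulo some prime.

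Let $I\ne\emptyset$. If $\ell\nmid\Delta$, the $k+1$ forms have distinct roots modulo $\ell$, and $\gamma_\ell(I)\ll\ell^{-2}$. If $\ba$ is not degenerate, then $\gamma_\ell(I)\ll\ell^{-1}$ for all $\ell$. In every case $|\gamma_\ell(I)|\le1$. It follows that $\fS(\ba)$ and $\fS^*(\ba)$ are always $\ll O(1)^{\omega(\Delta)}=L^{o(1)}$. For non-degenerate $\ba$, Rankin's trick with exponent $1/2$ gives
\[
 \fS(\ba)-\fS^*(\ba)\ll R_k^{-1/2}L^{o(1)}=o(1).
\]

Let $\ell\le k+1$. By the choice of the $W_i$, if $\ell\nmid n$ then $\ell\nmid s_i(n)$ for all $i$. So such a prime has $\rho(\ell)=1$ and causes no degeneracy.

If $\ell>k+1$ and $s_j$ vanishes identically modulo $\ell$, then $\ell\mid a_i$ for some $i\le j$, and hence $\ell\mid b_{ij}$. The number $b_{ij}$ does not depend on $a_i$, and it has $O(1)$ prime factors exceeding $L^{1/5}$. A given prime divides a proportion $O(L^{-1/5})$ of the elements of $\cA_i$. So the degenerate $\ba$ have proportion $O(L^{-1/5})$, and they contribute $o(1)$ to both averages.

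For the other $\ba$ we have $\rho(\ell)\le\min\{k+1,\ell-1\}$ for all $\ell$, so $\fS(\ba)\gg_k1$. In view of~\eqref{eq:truncated}, the theorem follows.\qed

\section{Proof of Theorems~\ref{thm:primes} and~\ref{thm:lower}}
Let $k\ge0$, let $\bh=(h_1,\dots,h_{k+1})$ consist of non-zero integers, and let $C\ge1$. Call a prime $q>|h_{k+1}|$ \emph{tame} if $\sum_{\ell\mid q+h_{k+1}}1/\ell\le C$. An \emph{$\bh$-forest} for $n$ is a rooted forest of depth $k$, labelled by pairwise distinct primes, such that
\begin{enumerate}
\item $n$ is the product of the labels of the roots;
\item if $q$ is a label at depth $j<k$, then $q+h_{j+1}$ is the product of the labels of its children and a positive divisor of $(k+1)!$;
\item all labels at depth $k$ are tame.
\end{enumerate}

\begin{prop}\label{prop:forest}
For every $\bh$ there is a constant $C$ with the following property. Fix integers $t,r\ge0$. Let $y$ be large, and let $\cF$ be any set of at most $r$ primes. Then
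\[
 \gg_t\frac{y(\log_2y)^{t-C}}{(\log y)^{k+1}}
\]
integers in $[y/C,y]$ have an $\bh$-forest with at most $C+t$ vertices and no label in $\cF$. If $t=0$, these integers can be taken to be primes, with every label either at most $(\log y)^C$ or in $[y/(\log y)^C,y]$.
\end{prop}

We first deduce the two theorems. Let $f_j$ satisfy (A.1) with shift $h_j$. Put $C_0=1$ and
\[
 C_j=((k+1)!)^{C+t}\max_{c\le C_{j-1}}f_j(c).
\]
Let $\cF$ consist of the primes up to a constant that exceeds all $C_j$, all $2|h_j|$ and the thresholds in (A.1). This is permitted because $C$ does not depend on $\cF$.

Take an integer $n$ from Proposition~\ref{prop:forest}, and let $m_j$ be the product of its labels at depth $j$. We claim that $F_j(n)=c_jm_j$ with $c_j\le C_j$ for $0\le j\le k$, where $F_0(n)=n$. If this holds for $j-1$, then $m_{j-1}$ is squarefree and coprime to $c_{j-1}$. Hence
\begin{equation}\label{eq:step}
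 F_j(n)=f_j(c_{j-1})\prod_{q\mid m_{j-1}}(q+h_j),
\end{equation}
and the claim for $j$ follows from property (2). It shows that $\Omega(F_j(n))\ll1$, and~\eqref{eq:step} shows that $F_j(n)\asymp F_{j-1}(n)$. Taking $t=0$ and $h_{k+1}=1$ proves Theorem~\ref{thm:primes}.

For Theorem~\ref{thm:lower} we use $(h_1,\dots,h_{k-1})$-forests, which have depth $k-2$. We replace $t$ by an integer exceeding $t+C$. Formula~\eqref{eq:step} is still valid for $j=k-1$, so $F_{k-1}(n)\asymp n$. By property (3), the sum of $1/\ell$ over $\ell\mid F_{k-1}(n)$ is bounded. Now (A.2) gives $F_k(n)\asymp n$, as required.

\begin{proof}[Proof of Proposition~\ref{prop:forest}]
By the Brun--Titchmarsh inequality, the mean of $\sum_{\ell\mid q+h_{k+1}}1/\ell$ over the primes $q$ in a large dyadic interval is bounded. So at least half of these primes are tame, if $C$ is large.

We use induction on $k$, and apply Theorem~\ref{thm:chains} with the shifts $-h_k,\dots,-h_1$, in this order. Thus
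\begin{equation}\label{eq:link}
 s_i+h_{k+1-i}=W_ia_is_{i-1}\qquad(1\le i\le k).
\end{equation}
The argument includes the case $k=0$, in which there are no multipliers, $\fS=1$, and the conclusion of Theorem~\ref{thm:chains} is trivial. Let $\Sigma$ be the sum of all $\theta\in\bigcup_i\Theta_i$, and define $x$ by $3((k+1)!)^kxL^\Sigma=y$.

\step{The multipliers.}
We treat the exponents $\theta\in\bigcup_i\Theta_i$ one after another. For $\theta\in\Theta_i$, apply the induction hypothesis at scale $L^\theta$, with $t=0$ and the tuple $(h_{k+2-i},\dots,h_{k+1})$. It gives at least $L^\theta/(\log L)^{O(1)}$ primes of size $\asymp L^\theta$, each with a tree of depth $i-1$ and bounded size. Every label is either $L^{\theta+o(1)}$, or it is \emph{small}, meaning at most $(\log L)^{O(1)}$.

There are only $(\log L)^{O(1)}$ possibilities for the set of small labels. So there is a set $\cQ_\theta$ of at least $L^\theta/(\log L)^{O(1)}$ of these primes which all have the same set of small labels. At each application we forbid $\cF$ together with the boundedly many small labels chosen for earlier exponents. Trees belonging to different $\theta$ then have no label in common. All constants here depend only on $\bh$.

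\step{The chains.}
Let $\mathcal M$ be the set of products of $t$ distinct tame primes from $(e^{\sqrt L},x^{1/(4t)}]\setminus\cF$, with $\mathcal M=\{1\}$ if $t=0$. Let $\cN$ be the set of $n=mq\sim x$ with $m\in\mathcal M$ and $q$ prime. Then
\[
 |\cN|\asymp\frac xL\sum_{m\in\mathcal M}\frac1m\gg_t\frac{x(\log L)^t}L,
\]
and $\cN$ is well distributed by the Siegel--Walfisz theorem. Proper prime powers are negligible in Theorem~\ref{thm:chains}. Hence the number of pairs $(\ba,n)$ for which $s_1(n),\dots,s_k(n)$ are all prime is
\[
 \mathcal J=(1+o(1))\frac{|\cN|}{L^k}\sum_\ba\fS(\ba)\gg_t\frac{y(\log L)^{t-O(1)}}{L^{k+1}},
\]
where the exponent $O(1)$ depends only on $\bh$.

Degenerate $\ba$ do not occur among these pairs. Fix a non-degenerate $\ba$, an $m\in\mathcal M$ and a prime $\ell\le L$. Apply~\eqref{eq:sieve} to the $q\equiv-h_{k+1}\pmod\ell$, sieving by the primes up to $x^{1/10}$ that do not divide $\ell m$. This shows that $\ell\mid q+h_{k+1}$ for $O_k(\fS(\ba)x/(m\ell L^{k+1}))$ of the pairs with these $\ba$ and $m$. The primes $\ell>L$ contribute $O(1)$ to $\sum_{\ell\mid q+h_{k+1}}1/\ell$. So this sum has mean $O_k(1)$ over all $\mathcal J$ pairs. If $C$ is large, then $q$ is tame for at least half of them. We also discard the pairs in which $q$ or some $s_i$ lies in $\cF$. This removes $O(1)$ values of $q$ for each $\ba$ and $m$, which is negligible.

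\step{The forest.}
For each remaining pair, place $s_i$ at depth $k-i$ for $1\le i\le k$, and place the prime factors of $s_0=n$ at depth $k$. The children of $s_i$ are the prime factors of $a_is_{i-1}$. Below each prime factor of $a_i$ we attach its tree. The new labels are distinct and exceed $e^{\sqrt L}$, while all labels in the attached trees are at most $L^{O(1)}$. By~\eqref{eq:link} we obtain an $\bh$-forest for $s_k\in[y/C,y]$ with all the stated properties.

Finally, different pairs give different integers $s_k$. Indeed, $W_ia_i$ is the part of $s_i+h_{k+1-i}$ composed of primes $\le e^{\sqrt L}$, so $s_k$ determines $\ba$ and $n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BEFS} Y.~Buttkewitz, C.~Elsholtz, K.~Ford and J.-C.~Schlage-Puchta, \emph{A problem of Ramanujan, Erd\H{o}s, and K\'atai on the iterated divisor function}, Int. Math. Res. Not. (2012), 4051--4061.
\bibitem{CD} S.~Chr\'etien and S.~Darses, \emph{Invertibility of random submatrices via tail decoupling and a matrix Chernoff inequality}, arXiv:1103.3063.
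\bibitem{ETT} C.~Elsholtz, M.~Technau and N.~Technau, \emph{The maximal order of iterated multiplicative functions}, arXiv:1709.04799.
\bibitem{Er} P.~Erd\H{o}s, \emph{Some remarks on the iterates of the $\varphi$ and $\sigma$ functions}, Colloq. Math. \textbf{17} (1967), 195--202.
\bibitem{EGPS} P.~Erd\H{o}s, A.~Granville, C.~Pomerance and C.~Spiro, \emph{On the normal behavior of the iterates of some arithmetic functions}, in: Analytic Number Theory (Allerton Park, 1989), Birkh\"auser, 1990, 165--204.
\bibitem{FKL} K.~Ford, S.~Konyagin and F.~Luca, \emph{Prime chains and Pratt trees}, Geom. Funct. Anal. \textbf{20} (2010), 1231--1258.
\bibitem{Gr} T.~H.~Gronwall, \emph{Some asymptotic expressions in the theory of numbers}, Trans. Amer. Math. Soc. \textbf{14} (1913), 113--122.
\bibitem{HR} H.~Halberstam and H.-E.~Richert, \emph{Sieve Methods}, Academic Press, 1974.
\bibitem{HeR} H.~A.~Helfgott and M.~Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.
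\bibitem{Hu} S.~D.~Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.
\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.
\bibitem{Li} J.~D.~Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.
\bibitem{LWW} G.~L\"u, Z.~Wang and J.~Wu, \emph{On the Hardy--Littlewood--Chowla conjecture}, arXiv:2610.20242.
\bibitem{Mai} H.~Maier, \emph{On the third iterates of the $\varphi$- and $\sigma$-functions}, Colloq. Math. \textbf{49} (1984), 123--130.
\bibitem{Mak} A.~M\k{a}kowski, \emph{On two conjectures of Schinzel}, Elem. Math. \textbf{31} (1976), 140--141.
\bibitem{MS} A.~M\k{a}kowski and A.~Schinzel, \emph{On the functions $\varphi(n)$ and $\sigma(n)$}, Colloq. Math. \textbf{13} (1964), 95--99.
\bibitem{MR} K.~Matom\"aki and M.~Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. \textbf{183} (2016), 1015--1056.
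\bibitem{MRT} K.~Matom\"aki, M.~Radziwi\l\l\ and T.~Tao, \emph{Correlations of the von Mangoldt and higher divisor functions I. Long shift ranges}, Proc. London Math. Soc. \textbf{118} (2019), 284--350.
\bibitem{OA} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{RV} M.~Rudelson and R.~Vershynin, \emph{Sampling from large matrices: an approach through geometric functional analysis}, J. ACM \textbf{54} (2007), Article~21.
\bibitem{Sch} A.~Schinzel, \emph{Ungel\"oste Probleme, Nr.~30}, Elem. Math. \textbf{14} (1959), 60--61.
\bibitem{Sh} P.~Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.
\bibitem{Tr} J.~A.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.
\bibitem{Wi} S.~Wigert, \emph{Sur l'ordre de grandeur du nombre des diviseurs d'un entier}, Ark. Mat. Astr. Fys. \textbf{3} (1907), no.~18, 1--9.
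\end{thebibliography}
\end{document}
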